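\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Half}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\SLE}{\mathrm{SLE}}

\title{The Weyl--Berry conjecture for SLE and Brownian drums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Omega$ be the inside of an $\SLE_\kappa$ loop, $\kappa\le4$, or a disk cut along a chordal $\SLE_\kappa$, $\kappa<8$. We prove that almost surely the Dirichlet eigenvalue counting function of $\Omega$ has a second term of order $\lambda^{d/2}$, $d=1+\kappa/8$, whose coefficient is a deterministic multiple of the Minkowski content of the curve. This covers the region enclosed by the outer boundary of a planar Brownian loop. One ingredient is deterministic: for a fractal boundary in any dimension, a two-term law for the heat trace implies a two-term law for the counting function.
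\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded open set, and let $N_\Omega(\lambda)$ be the number of eigenvalues of its Dirichlet Laplacian that do not exceed $\lambda$. Weyl's law says that $N_\Omega(\lambda)\sim W(\lambda)|\Omega|$. Here $|\cdot|$ is volume, $W(\lambda)=(2\pi)^{-n}\omega_n\lambda^{n/2}$, and $\omega_n$ is the volume of the unit ball. For smooth domains with few periodic billiard orbits, the remainder
\[
R_\Omega(\lambda)=W(\lambda)|\Omega|-N_\Omega(\lambda)
\]
is asymptotic to a multiple of $\lambda^{(n-1)/2}$ times the surface area \cite{Ivr}. Berry \cite{Berry} conjectured that if the boundary has dimension $d\in(n-1,n)$, then $R_\Omega(\lambda)$ is asymptotic to a multiple of $\lambda^{d/2}$ times the $d$-dimensional size of the boundary. Brossard and Carmona \cite{BC} showed that Hausdorff dimension is the wrong notion here. Lapidus \cite{Lap} proved that $R_\Omega(\lambda)=O(\lambda^{d/2})$ when the upper Minkowski content is finite, and restated the conjecture in terms of Minkowski content. In this form it is true for $n=1$ \cite{LP93}. For $n\ge2$ it fails for general sets \cite{LP96}, and the problem is to decide for which fractal drums it holds.

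Second terms have been found for domains assembled from explicit pieces or cut by regular families of cracks \cite{FV,LV,MV}, and for random fractal strings \cite{CCH}. For snowflakes there are precise results on heat flow \cite{FLV,BH}. To our knowledge, the conjectured law for $N_\Omega$ has not been proved for any domain bounded by a nowhere rectifiable Jordan curve. In this paper we prove it for the canonical random curves of this kind, the Schramm--Loewner evolutions (SLE), including the outer boundary of a Brownian loop.

We now set up the statements. Except in Theorem \ref{T:taub} and its proof, we take $n=2$, fix $0<\kappa<8$, and put
\[
d=1+\kappa/8,\qquad \eta=2-d\in(0,1),\qquad \alpha=8/\kappa-1>0.
\]
For a set $A$ let $A^r=\{z:\dist(z,A)\le r\}$, and define
\[
m_r^A(dz)=r^{-\eta}1_{A^r}(z)\,dz,\qquad \Cont(A)=\lim_{r\downarrow0}m_r^A(\C)
\]
when the limit exists. If $\gamma$ is a chordal $\SLE_\kappa$ in a domain $D$, then by the work of Lawler and Rezaei \cite{LR}, $m_r^\gamma$ converges vaguely in $D$ to a measure $\mu$, the Minkowski content measure; see Appendix \ref{A:cont}. Let $b$ be an independent planar Brownian bridge from $0$ to $0$ of duration $1$. All Brownian motions in $\R^n$ have generator $\Delta$.

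The first theorem identifies the local effect of the curve on the heat kernel.

\begin{thm}\label{T:local}
There exists $A_\kappa\in(0,\infty)$ such that the following holds for chordal $\SLE_\kappa$ in any domain $D$. Almost surely, for every continuous $\varphi$ with compact support in $D\cap\C$,
\[
\lim_{\eps\downarrow0}\eps^{-\eta}\int\varphi(z)\,
\Prob\big[(z+\eps b)\cap\gamma\ne\emptyset\,\big|\,\gamma\big]\,dz
=A_\kappa\int\varphi\,d\mu .
\]
If $\kappa\le4$ and the integral on the left is restricted to one side of $\gamma$, then the same holds with $A_\kappa/2$.
\end{thm}

This will give the second term of the heat trace $Z_\Omega(t)=\operatorname{Tr}e^{t\Delta_\Omega}$. Karamata's theorem does not transfer a second term from $Z_\Omega$ to $N_\Omega$, since $R_\Omega$ is not monotone. The next theorem shows that the transfer is nevertheless valid for fractal boundaries.

\begin{thm}\label{T:taub}
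Let $n\ge1$ and $n-1<d<n$. Let $\Omega\subset\R^n$ be a bounded open set with $|(\partial\Omega)^r|=O(r^{n-d})$ as $r\downarrow0$. If
\[
Z_\Omega(t)=\frac{|\Omega|}{(4\pi t)^{n/2}}-A\,t^{-d/2}+o(t^{-d/2}),\qquad t\downarrow0,
\]
then
\[
N_\Omega(\lambda)=W(\lambda)|\Omega|-\frac{A}{\Gamma(1+d/2)}\,\lambda^{d/2}+o(\lambda^{d/2}),\qquad\lambda\to\infty .
\]
\end{thm}

Our main results follow from these two theorems. Put $c_\kappa=A_\kappa/(8\pi\Gamma(1+d/2))$.

\begin{thm}\label{T:disk}
Let $\gamma$ be a chordal $\SLE_\kappa$ in the unit disk $\D$ from $-1$ to $1$, $0<\kappa<8$. Almost surely $0<\Cont(\gamma)<\infty$ and
\[
N_{\D\setminus\gamma}(\lambda)=\frac\lambda4-2c_\kappa\Cont(\gamma)\,\lambda^{d/2}+o(\lambda^{d/2}).
\]
If $\kappa\le4$, then almost surely each of the two components $\Omega$ of $\D\setminus\gamma$ satisfies
\begin{equation}\label{WB}
N_\Omega(\lambda)=\frac{|\Omega|}{4\pi}\,\lambda-c_\kappa\Cont(\partial\Omega)\,\lambda^{d/2}+o(\lambda^{d/2}).
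\end{equation}
\end{thm}

\begin{thm}\label{T:loop}
Let $\kappa\le4$. For almost every loop under the $\SLE_\kappa$ loop measure, the bounded component $\Omega$ of its complement satisfies \eqref{WB}, with $0<\Cont(\partial\Omega)<\infty$. In particular, \eqref{WB} holds almost surely, with $\kappa=8/3$ and $d=4/3$, for the domain enclosed by the outer boundary of a planar Brownian bridge from $0$ to $0$.
\end{thm}

Thus the spectrum determines both the dimension of the curve and its Minkowski content. We do not compute $c_\kappa$. It was recently shown that $\mu$ is a multiple of the Hausdorff measure with gauge $r^d(\log\log(1/r))^{(2-d)/2}$ \cite{OAI,Zhan26}. So, up to a correction of the gauge, the coefficient is also of the kind that Berry proposed.

The proof of Theorem \ref{T:local} uses the idea with which Holden, Lawler, Li and Sun \cite{HLLS} constructed the Minkowski content of Brownian cut points. A path conditioned to come very close to a point converges to an invariant measure, at a rate exponential in the number of scales. Ratios of one-point functions at different scales therefore converge at a summable rate, and a second moment estimate upgrades this to almost sure convergence. Related schemes appear in \cite{GPS,LR,HTLS}. In \cite{HLLS} the quantity being counted is the indicator that the point is close to the set. We observe that, after the initial configuration has been forgotten, \emph{every} sufficiently regular local observable has the same one-point function up to a constant. We apply this to the probability that a small Brownian loop hits the curve. In place of a sharp two-point function we use orthogonality of martingale increments, so an upper bound for the two-point function is enough.

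For Theorem \ref{T:taub} we show that cutting a domain along a surface changes the counting function by little more than the area of the cut, provided that the energy is shifted slightly. The proof of this estimate adapts the method of Hundertmark, Killip, Nakamura, Stollmann and Veseli\'c \cite{HKNSV} for the spectral shift function. We cut along a Whitney decomposition, as in \cite{Lap}, with a different energy shift at each scale. This yields a one-sided Tauberian condition for $R_\Omega$.

Section \ref{S:prelim} collects facts about SLE and defines local observables. Section \ref{S:inv} proves the sharp one-point estimate, and Section \ref{S:proofs} proves the four theorems. The appendices concern the Minkowski content measure and a Brownian bridge estimate.

We write $B(z,r)$ for an open ball. The constants $c,C$ are positive and may change from line to line. They may depend on $\kappa$ and on the observable under consideration; any further dependence is stated.

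\section{SLE and local observables}\label{S:prelim}

By a domain for SLE we mean a simply connected domain $D$ in the Riemann sphere, with nondegenerate locally connected boundary and two marked prime ends. Let $\Phi:D\to\Half$ be a conformal map taking these to $0$ and $\infty$. We parametrize $\gamma$ so that $\Phi\circ\gamma$ has Loewner maps $g_t$ with $\partial_tg_t=2/(g_t-U_t)$, where $U$ is a real Brownian motion with variance $\kappa t$. Let $(\F_t)$ be its filtration. Let $D_t$ be the component of $D\setminus\gamma[0,t]$ adjacent to the target. For $z\in D_t\cap\C$, write
\[
\xi_t(z)=g_t(\Phi(z))-U_t,\qquad\theta_t(z)=\arg\xi_t(z),
\]
and let $\Upsilon_t(z)$ be the conformal radius of $D_t$ seen from $z$. We abbreviate $\theta=\theta_0(z)$ and $\Upsilon=\Upsilon_0(z)$.

Besides conformal invariance and the domain Markov property, we use the following facts.
\begin{itemize}
\item[(S1)] The curve $\Phi\circ\gamma$ is continuous and tends to $\infty$, and it is simple for $\kappa\le4$ \cite{RS}. There is $\beta=\beta(\kappa)\in(0,1)$ such that it is almost surely $\beta$-H\"older on bounded time intervals \cite{Lind,JVL}.
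\item[(S2)] For $\kappa\le4$, the probability that $z$ lies to the left of $\gamma$ is
\[
\int_0^\theta\sin^{\alpha-1}y\,dy\Big/\int_0^\pi\sin^{\alpha-1}y\,dy;
\]
see \cite{Sch}.
\item[(S3)] For compact $V\subset D\cap\C$ there is $C=C(D,V)$ such that, for $z\ne w$ in $V$ and small $\delta$,
\[
\Prob[\dist(z,\gamma)\le\delta,\ \dist(w,\gamma)\le\delta]\le C\delta^{2\eta}|z-w|^{-\eta}.
\]
This follows from \cite[Theorem 1.1]{RZ}, since $\Phi$ is bi-Lipschitz near $V$.
\end{itemize}
We also use the Beurling estimate. If $K\subset\C$ is a closed connected set that meets both the closure of $B(z,r)$ and the complement of $B(z,r')$, then Brownian motion from $z$ leaves $B(z,r')$ before hitting $K$ with probability at most $C(r/r')^{1/2}$.

Let $M\ge0$ and $0\le v\le1$. Call two closed sets $K,K'\subset\C$ \emph{$(M,v)$-close} if every point of $K\cap B(0,M)$ lies within distance $v$ of $K'$ and on a component of $K$ of diameter at least $1$, and the same is true with $K$ and $K'$ exchanged. An \emph{observable} is a measurable function $f$ on closed sets that is invariant under rotations about $0$, satisfies $f(\emptyset)=0$, and satisfies
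\begin{equation}\label{reg}
|f(K)-f(K')|\le C\big(v^{p}+e^{-M}\big)\quad\text{if $K,K'$ are $(M,v)$-close},
\end{equation}
where $p=1/4$. Taking $K'=\emptyset$ gives
\begin{equation}\label{tail}
|f(K)|\le Ce^{-\dist(0,K)}.
\end{equation}
The two observables we need are
\[
f_0(K)=(1-\dist(0,K))_+,\qquad f_1(K)=\Prob[b\cap K\ne\emptyset].
\]
Condition \eqref{reg} is immediate for $f_0$. For $f_1$ it is verified in Appendix \ref{A:bridge}.

The symbol $\chi(z)$ stands for the constant $1$ or, if $\kappa\le4$, for the indicator that $z$ lies on a specified side of $\gamma$. For an observable $f$ we write
\[
f^\eps(z)=f\big((\gamma-z)/\eps\big).
\]

\section{Invariant measure for SLE conditioned to approach a point}\label{S:inv}

For $k\ge0$ let $\tau_k$ be the first time $t$ at which $\Upsilon_t(z)=e^{-k}\Upsilon$. The process $\Upsilon_t^{-\eta}\sin^\alpha\theta_t$ is a local martingale. After weighting by it, $k\mapsto\theta_{\tau_k}$ is a radial Bessel process on $(0,\pi)$. Its invariant density is proportional to $\sin^{\alpha+1}y$, and its transition density converges to the invariant one exponentially fast, uniformly in relative error. Undoing the weighting gives the following standard statement; see \cite[Section 2]{LW} and \cite[Section 2]{LR}. There is $u_0>0$ such that, for $k\ge1$,
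\begin{equation}\label{qsd}
\Prob[\tau_k<\infty,\ \theta_{\tau_k}\in dy]
=e^{-\eta k}\sin^\alpha\theta\,\big[1+O(e^{-u_0k})\big]\,\nu(dy),
\end{equation}
uniformly in $\theta$ and $y$. Here $\nu(dy)=c\sin y\,dy$ is normalized by $\int_0^\pi\sin^\alpha y\,\nu(dy)=1$. The measure $\nu$ plays the role that the quasi-invariant measure on non-intersecting Brownian paths plays in \cite{HLLS}.

Throughout this section, $B(z,r)\subset D$, and $\phi:D\to\D$ is the conformal map with $\phi(z)=0$ and $\phi'(z)=1/\Upsilon$. By the Schwarz lemma, $\Upsilon\ge r$. No constant depends on $D$, $z$ or $r$.

\begin{lemma}\label{L:upper}
For all $s>0$ we have $\Prob[\dist(z,\gamma)\le s]\le C(s/r)^\eta$. If $s\le r/15$, then
\[
\Prob[\dist(z,\gamma)\le s]\le C(s/r)^\eta\sin^\alpha\theta .
\]
\end{lemma}

\begin{proof}
It suffices to consider $s\le r/15$. If $\dist(z,\gamma)\le s$, then $\phi(\gamma)$ comes within $s/r$ of $0$, by the Schwarz lemma. Koebe's theorem then gives $\tau_k<\infty$ for $k=\log(r/5s)\ge1$. Now apply \eqref{qsd}.
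\end{proof}

Fix $f$ and $\chi$. Let $H(\theta,\eps)=\E[\chi(0)f^\eps(0)]$ for SLE in $\D$ with angle $\theta$ at the origin. This is well defined because $f$ is rotation invariant. By \eqref{tail} and Lemma \ref{L:upper},
\begin{equation}\label{Hbound}
|H(\theta,\eps)|\le C\sum_{j\ge0}e^{-j}\big((j+1)\eps\big)^\eta\le C\eps^\eta .
\end{equation}

\begin{lemma}\label{L:dist}
For $\eps\le r$,
\[
\E[\chi(z)f^\eps(z)]=H(\theta,\eps/\Upsilon)+O\big((\eps/r)^{\eta+p/2}\big).
\]
\end{lemma}

\begin{proof}
Put $x=\eps/r$, which we may assume small, and $M=2\log(1/x)$. Let $K=(\gamma-z)/\eps$ and $K'=\Upsilon\phi(\gamma)/\eps$. Since $\phi$ preserves sides, $\E[\chi(z)f(K')]=H(\theta,\eps/\Upsilon)$.

The distortion theorem gives $|\Upsilon\phi(z+w)-w|\le C|w|^2/r$ for $|w|\le r/2$. In particular, the image of $B(z,2M\eps)$ under $\Upsilon\phi$ contains $B(0,M\eps)$. Hence $K$ and $K'$ are $(M,CM^2x)$-close, and both miss $B(0,M)$ unless $\dist(z,\gamma)\le2M\eps$. By \eqref{reg}, \eqref{tail} and Lemma \ref{L:upper},
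\[
\E|f(K)-f(K')|\le Cx^2+C(M^2x)^p(Mx)^\eta\le Cx^{\eta+p/2}.\qedhere
\]
\end{proof}

We can now prove the sharp one-point estimate.

\begin{prop}\label{P:one}
There exist $u>0$ and a constant $c(f,\chi)$, not depending on the domain, such that for $\eps\le r$,
\[
\E[\chi(z)f^\eps(z)]=c(f,\chi)\,(\eps/\Upsilon)^\eta\sin^\alpha\theta+O\big((\eps/r)^{\eta+u}\big).
\]
Moreover, $c(f_0,1)>0$ and $c(f_1,1)>0$. If $\kappa\le4$ and $\chi$ is the indicator of either side, then $c(f_1,\chi)=c(f_1,1)/2$.
\end{prop}

\begin{proof}
By Lemma \ref{L:dist} it is enough to treat $D=\D$ and $z=0$, with $\eps$ small. Let
\[
a(y)=y^{-\eta}\int_0^\pi H(\theta',y)\,\nu(d\theta').
\]
Take $y\in[\eps^{2/3},\eps^{1/3}]$ and define $k$ by $y=\eps e^k$.

On $\{\tau_k=\infty\}$ the curve misses $B(0,e^{-k}/4)$, so $|f^\eps(0)|\le Ce^{-1/(4y)}$. On $\{\tau_k<\infty\}$ the part $\gamma[0,\tau_k]$ misses this ball. By \eqref{reg} with $v=0$, discarding that part changes $f^\eps(0)$ by at most $Ce^{-1/(4y)}$. The rest of the curve is an SLE in $D_{\tau_k}$, a domain of conformal radius $e^{-k}$. Lemma \ref{L:dist} therefore gives
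\[
\E[\chi(0)f^\eps(0)\mid\F_{\tau_k}]=H(\theta_{\tau_k},y)+O(y^{\eta+p/2})
\quad\text{on }\{\tau_k<\infty\}.
\]
Integrate this using \eqref{qsd} and \eqref{Hbound}. Since $e^{-k}\le\eps^{1/3}$, we obtain, for some $u>0$,
\begin{equation}\label{step}
\eps^{-\eta}H(\theta,\eps)=a(y)\sin^\alpha\theta+O(\eps^{u}).
\end{equation}

Integrating \eqref{step} against $\nu$ shows that $a(y)=a(\eps)+O(\eps^u)$ for all $y\in[\eps^{2/3},\eps^{1/3}]$. Equivalently, $|a(y)-a(y')|\le Cy^{3u}$ whenever $y^2\le y'\le y$. Summing along $y,y^2,y^4,\dots$ shows that $a(y)$ has a limit $c(f,\chi)$ as $y\downarrow0$, with error $O(y^{3u})$. Now \eqref{step} with $y=\eps^{1/3}$ proves the first assertion.

If $\tau_{\log(2/\eps)}<\infty$, then $f_0^\eps(0)\ge1/2$. So $c(f_0,1)>0$ by \eqref{qsd}. With positive probability $b$ disconnects $B(0,1)$ from $\partial B(0,2)$. Hence $f_1^\eps(0)\ge cf_0^\eps(0)$ for $\eps<1/2$, and $c(f_1,1)>0$. Finally, a reflection preserves $f_1$ and $\sin\theta$ and exchanges the two sides, which gives the last assertion.
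\end{proof}

\section{Proofs}\label{S:proofs}

\subsection{Proof of Theorem \ref{T:local}}

Fix $\varphi$ with compact support $V$, and a compact neighborhood $V'\subset D\cap\C$ of $V$. In this subsection constants may depend on $D,\Phi,\varphi$ and $V'$, and $\eps$ is small. Let
\[
Y(z)=Y^\eps(z)=\chi(z)f_1^\eps(z)-Kf_0^\eps(z),\qquad K=\frac{c(f_1,\chi)}{c(f_0,1)}.
\]
The constant $K$ is chosen so that the leading terms in Proposition \ref{P:one} cancel. We will show that almost surely
\begin{equation}\label{goal}
\eps^{-\eta}\int\varphi(z)Y^\eps(z)\,dz\longrightarrow0 .
\end{equation}

Choose the exponents and scales
\[
u_1=\frac{\alpha\wedge1}{8},\quad a_1=\frac{u_1}8,\quad a_2=\frac{a_1p}2\wedge\frac\beta{32},
\]
\[
s=\eps^{1+a_1},\quad\delta=\eps^{1-a_2},\quad h=\delta^{1/2},\quad\rho=\delta^{\beta/4},\quad M=2\log(1/\eps).
\]
For $z\in V$ let $\sigma=\sigma_z$ be the first time that $|\gamma(t)-z|\le\delta$. By Lemma \ref{L:upper}, $\Prob[\sigma<\infty]\le C\delta^\eta$. Define the martingale increment
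\[
X(z)=1_{\{\sigma<\infty\}}\big(\E[Y(z)\mid\F_{\sigma+h}]-\E[Y(z)\mid\F_\sigma]\big).
\]
The Markov property provides versions that are jointly measurable in $z$ and the curve.

\begin{lemma}\label{L:L1}
There is $u_2>0$ such that $\E|Y(z)-X(z)|\le C\eps^{\eta+u_2}$ for all $z\in V$.
\end{lemma}

\begin{proof}
On $\{\sigma=\infty\}$ we have $|Y(z)|\le Ce^{-\delta/\eps}$ by \eqref{tail}. We prove that on $\{\sigma<\infty\}$,
\begin{align}
\big|\E[Y(z)\mid\F_\sigma]\big|&\le C(\eps/\delta)^{\eta+u},\label{early}\\
\E\Big[\big|Y(z)-\E[Y(z)\mid\F_{\sigma+h}]\big|\ \Big|\ \F_\sigma\Big]&\le C\eps^{a_1p}.\label{late}
\end{align}
Multiplied by $\Prob[\sigma<\infty]$, these bounds are at most $C\eps^{\eta+a_2u}$ and $C\eps^{\eta+a_1p/2}$, respectively. So they imply the lemma.

For \eqref{early}, note that $\gamma[0,\sigma]$ misses $B(z,\delta)$. If $z\notin D_\sigma$, the whole curve misses this ball and \eqref{tail} applies. Otherwise $B(z,\delta)\subset D_\sigma$. Discarding $\gamma[0,\sigma]$ changes $Y(z)$ by at most $Ce^{-\delta/\eps}$. Proposition \ref{P:one}, applied in $D_\sigma$ with $r=\delta$, then gives \eqref{early}.

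For \eqref{late}, put $T=\sigma+h$. We first show that for each $w\in B(z,\delta)$,
\begin{equation}\label{angle}
\E\big[1_{\{w\in D_T\}}\sin^\alpha\theta_T(w)\ \big|\ \F_\sigma\big]\le C\delta^{u_1}.
\end{equation}
We may assume that $w\in D_\sigma$. The function $\operatorname{Im}g_\sigma$ is harmonic in $\Phi(D_\sigma)$, vanishes on its boundary, and is at most the imaginary part of its argument. The curve $\Phi(\gamma[0,\sigma])$ joins $\R$ to a point within $C\delta$ of $\Phi(w)$. The Beurling estimate thus gives $\operatorname{Im}\xi_\sigma(w)\le C\delta^{1/2}$. Since $\operatorname{Im}\xi_t(w)$ decreases in $t$, the same bound holds at time $T$.

The real part $x_t=\operatorname{Re}\xi_t(w)$ satisfies $dx_t=2x_t|\xi_t(w)|^{-2}\,dt-dU_t$. By Tanaka's formula, as long as $w\in D_t$, the process $|x_t|$ is the sum of a nondecreasing process and a Brownian motion $\widetilde U$ with variance $\kappa t$. Extend $\widetilde U$ as a Brownian motion after $w$ is swallowed. On $\{w\in D_T\}$ we get
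\[
|x_T|\ge\max_{\sigma\le t\le T}(\widetilde U_T-\widetilde U_t).
\]
Given $\F_\sigma$, the right side is the absolute value of a centered normal variable with variance $\kappa h$. It is less than $\delta^{3/8}$ with probability at most $C\delta^{3/8}h^{-1/2}=C\delta^{1/8}$. If it is not, then $\sin\theta_T(w)\le C\delta^{1/8}$. This proves \eqref{angle}.

Let $G$ be the event that after time $T$ the curve visits a point of $B(z,M\eps)$ at distance more than $20s$ from $\gamma[0,T]$. On $G$ there is a point $w\in s\mathbb Z^2\cap B(z,2M\eps)$ such that $B(w,19s)\subset D_T$ and the curve later comes within $s$ of $w$. There are at most $CM^2\eps^{-2a_1}$ choices of $w$. By Lemma \ref{L:upper} in $D_T$ and \eqref{angle},
\[
\Prob[G\mid\F_\sigma]\le CM^2\eps^{-2a_1}\delta^{u_1}\le CM^2\eps^{2a_1}\le C\eps^{a_1p}.
\]
Here we used $\delta\le\eps^{1/2}$. Off $G$, the sets $(\gamma-z)/\eps$ and $(\gamma[0,T]-z)/\eps$ are $(M,20\eps^{a_1})$-close.

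If $\chi$ is the indicator of a side, let $\chi'$ be the value of $\chi(z)$ that is more likely given $\F_T$. By (S2) in $D_T$ and \eqref{angle},
\[
\Prob[\chi'\ne\chi(z)\mid\F_\sigma]\le C\delta^{u_1}.
\]
If $\chi=1$, let $\chi'=1$. Define $Y'$ like $Y(z)$, with $\chi'$ and $\gamma[0,T]$ in place of $\chi(z)$ and $\gamma$. Then $Y'$ is $\F_T$-measurable. The preceding estimates and \eqref{reg} give $\E[|Y(z)-Y'|\mid\F_\sigma]\le C\eps^{a_1p}$. This implies \eqref{late}.
\end{proof}

We turn to the second moment. Let $\zeta$ be the first time $t$ for which some $t'\in[(t-h)_+,t]$ satisfies
\[
\gamma(t),\gamma(t')\in V',\qquad|\gamma(t)-\gamma(t')|\ge\rho .
\]
This is a stopping time. By (S1), the visits to $V'$ occur in a bounded time interval, on which $\Phi\circ\gamma$ is $\beta$-H\"older. Also $\Phi^{-1}$ is Lipschitz on $\Phi(V')$, and $h^\beta=\rho^2$. Hence almost surely $\zeta=\infty$ for all small $\eps$. Put
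\[
X'(z)=X(z)1_{\{\sigma_z<\zeta\}} .
\]

\begin{lemma}\label{L:L2}
We have $\E\big[\big(\eps^{-\eta}\int\varphi(z)X'(z)\,dz\big)^2\big]\le C\eps^{\beta/16}$.
\end{lemma}

\begin{proof}
The variable $X'(z)$ is bounded and $\F_{\sigma_z+h}$-measurable, and $\E[X'(z)\mid\F_{\sigma_z}]=0$.

Suppose that $|z-w|>3\rho$. If $\sigma_z,\sigma_w<\zeta$, then $|\gamma(\sigma_z)-\gamma(\sigma_w)|\ge\rho$, and so $|\sigma_z-\sigma_w|>h$. The variable $X'(z)1_{\{\sigma_z+h<\sigma_w\}}$ is $\F_{\sigma_w}$-measurable, so it is orthogonal to $X'(w)$. The same is true with $z$ and $w$ exchanged. Therefore $\E[X'(z)X'(w)]=0$.

For $|z-w|\le3\rho$, (S3) gives $\E|X'(z)X'(w)|\le C\delta^{2\eta}|z-w|^{-\eta}$. The second moment is thus at most
\[
C(\delta/\eps)^{2\eta}\rho^{d}\le C\eps^{-2a_2}\rho\le C\eps^{\beta/16}.\qedhere
\]
\end{proof}

Let $\eps_j=j^{-q}$, with $q$ so large that $\sum_j(\eps_j^{u_2}+\eps_j^{\beta/16})<\infty$. Lemmas \ref{L:L1} and \ref{L:L2}, together with the fact that $\zeta=\infty$ eventually, prove \eqref{goal} almost surely along $(\eps_j)$.

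Now let $\eps_{j+1}\le\eps\le\eps_j$ and $M=2\log(1/\eps_j)$. The sets $(\gamma-z)/\eps$ and $(\gamma-z)/\eps_j$ are $(M,CM/j)$-close. Both miss $B(0,M)$ unless $\dist(z,\gamma)\le M\eps_j$. By Lemma \ref{L:cont}, almost surely $|V\cap\gamma^r|=O(r^\eta)$. Hence
\[
\int_V|Y^\eps(z)-Y^{\eps_j}(z)|\,dz=O\big((M/j)^p(M\eps_j)^\eta+\eps_j^2\big)=o(\eps_j^\eta),
\]
and \eqref{goal} holds in full.

Finally, $f_0^\eps(z)=\int_0^11_{\{\dist(z,\gamma)\le v\eps\}}\,dv$. By Lemma \ref{L:cont} and dominated convergence,
\[
\eps^{-\eta}\int\varphi f_0^\eps\,dz=\int_0^1v^\eta\int\varphi\,dm^\gamma_{v\eps}\,dv\longrightarrow\frac1{1+\eta}\int\varphi\,d\mu .
\]
Together with \eqref{goal} and Proposition \ref{P:one}, this proves the theorem for the given $\varphi$, with
\[
A_\kappa=\frac{c(f_1,1)}{(1+\eta)\,c(f_0,1)} .
\]
The measures involved are nonnegative, so a countable family of test functions gives the statement for all $\varphi$ at once. \qed

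\subsection{Proof of Theorem \ref{T:taub}}

In this subsection the ambient dimension $n$ is arbitrary. For a bounded open set $G$, let $T_G=e^{\Delta_G}$, extended by zero to $L^2(\R^n)$. This is a nonnegative operator. If $B$ is Brownian motion, then
\[
T_Gg(x)=\E^x[g(B_1);\,B[0,1]\subset G].
\]
Since $Z_G(t)\le(4\pi t)^{-n/2}|G|$, we have
\begin{equation}\label{crude}
N_G(E)\le e\,Z_G(1/E)\le C|G|E^{n/2}.
\end{equation}
Counting lattice points shows that an open cube $Q$ of side $\ell\ge1$ satisfies
\begin{equation}\label{cube}
W(E)|Q|-C\ell^{n-1}\le N_Q(E)\le W(E)|Q|,\qquad 0\le E\le2 .
\end{equation}

\begin{lemma}\label{L:cut}
There are $C$ and $r_0$, depending only on $n$, with the following property. Let $G$ be bounded and open, and let $\Sigma$ be a closed set covered by $m$ unit balls. Then for $E\le2$ and $r\ge r_0$,
\[
N_G(E)\le N_{G\setminus\Sigma}(E+e^{-r})+Cmr^{2n}.
\]
\end{lemma}

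\begin{proof}
Let $G'=\{x\in G:\dist(x,\Sigma)<r\}$, so that $|G'|\le Cmr^n$. Consider the symmetric operator
\[
S=(T_G-T_{G\setminus\Sigma})-(T_{G'}-T_{G'\setminus\Sigma}).
\]
Then $Sg(x)$ is the expectation of $g(B_1)$ on the event that $B[0,1]$ stays in $G$, hits $\Sigma$, and is not contained in $G'$. On this event the path has diameter at least $r$. So $S$ has a nonnegative symmetric kernel whose row integrals are at most $Ce^{-cr^2}$. By Schur's test, $\|S\|\le Ce^{-cr^2}$.

By \eqref{crude}, $T_{G'}$ has at most $Cmr^{2n}$ eigenvalues larger than $e^{-r^2}$. Let $\mathcal L$ be the orthogonal complement of the corresponding eigenfunctions. Since $T_{G'\setminus\Sigma}\ge0$, every unit vector $g\in\mathcal L$ satisfies
\[
\langle g,T_{G\setminus\Sigma}\,g\rangle\ge\langle g,T_Gg\rangle-Ce^{-cr^2}.
\]
Intersect $\mathcal L$ with the span of the eigenfunctions of $T_G$ whose eigenvalues are at least $e^{-E}$. The intersection has dimension at least $N_G(E)-Cmr^{2n}$. On it, the quadratic form of $T_{G\setminus\Sigma}$ is at least
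\[
e^{-E}-Ce^{-cr^2}\ge\exp(-E-e^{-r}),
\]
provided that $r_0$ is large. The min-max principle finishes the proof.
\end{proof}

From now on constants may depend on $\Omega$ and $d$. Put $\omega(L)=L^{n-1-d}(\log L)^{2n}$, which tends to $0$ as $L\to\infty$.

\begin{prop}\label{P:slow}
Under the volume assumption of Theorem \ref{T:taub}, $|R_\Omega(\lambda)|\le C\lambda^{d/2}$ for all $\lambda>0$. Moreover, for all large $L$ and all $\lambda\ge\lambda_0(L)$,
\begin{equation}\label{slow}
R_\Omega(\lambda x)\le R_\Omega(\lambda)+C\omega(L)\lambda^{d/2},\qquad 1+\frac1L\le x\le1+\frac2L .
\end{equation}
\end{prop}

\begin{proof}
Let $G=\sqrt\lambda\,\Omega$ and $\Lambda=\lambda^{d/2}$, so that $R_G(x)=R_\Omega(\lambda x)$. Take $\lambda$ so large that $\diam G>L$. Let $\ell_j=2^jL$, and let $J$ be the least index with $\ell_J\ge\diam G$. Let $\mathcal Q_j$ be the set of closed cubes of the grid $\ell_j\mathbb Z^n$ that meet $\partial G$. The volume assumption gives
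\[
\#\mathcal Q_j\le C\Lambda\ell_j^{-d},\qquad 0\le j\le J .
\]
The cubes of $\mathcal Q_J$ cover $G$. Put $G_J=G$. For $j<J$, let $G_j$ be the part of $G$ lying in the interiors of the cubes of $\mathcal Q_j$.

For $j<J$, divide each cube of $\mathcal Q_{j+1}$ into $2^n$ equal cubes, and let $\Sigma_j$ be the union of their boundaries. Then $\Sigma_j$ is covered by $C\Lambda\ell_j^{n-1-d}$ unit balls. The set $G_{j+1}\setminus\Sigma_j$ is the disjoint union of $G_j$ and a family $\mathcal W_j$ of at most $C\Lambda\ell_j^{-d}$ open cubes of side $\ell_j$. We have
\[
|G|=|G_0|+\sum_j\sum_{Q\in\mathcal W_j}|Q|,\qquad|G_0|\le C\Lambda L^{n-d}.
\]
Domain monotonicity and the lower bound in \eqref{cube} give, for $1\le x\le2$,
\begin{equation}\label{up}
R_G(x)\le R_{G_0}(x)+C\sum_j\Lambda\ell_j^{n-1-d}\le R_{G_0}(x)+C\Lambda\omega(L).
\end{equation}

For the opposite bound, put $E_J=1$ and $E_j=E_{j+1}+\ell_j^{-2}$. Then $E_j\le1+2\ell_j^{-2}$. Apply Lemma \ref{L:cut} to $G_{j+1}$ and $\Sigma_j$ with $r=2\log\ell_j$:
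\[
N_{G_{j+1}}(E_{j+1})\le N_{G_j}(E_j)+\sum_{Q\in\mathcal W_j}N_Q(E_j)+C\Lambda\omega(\ell_j).
\]
By \eqref{cube}, $N_Q(E_j)\le W(1)|Q|+C\ell_j^{n-2}$ for $Q\in\mathcal W_j$. Summing over $j$ gives
\[
N_G(1)\le N_{G_0}(E_0)+W(1)\big(|G|-|G_0|\big)+C\Lambda\omega(L).
\]
Let $1+1/L\le x\le1+2/L$. Then $E_0\le x$ and
\[
(W(x)-W(1))|G_0|\le C\Lambda L^{n-1-d}.
\]
It follows that
\begin{equation}\label{down}
R_G(1)\ge R_{G_0}(x)-C\Lambda\omega(L).
\end{equation}
Now \eqref{up} and \eqref{down} imply \eqref{slow}.

For one fixed $L$, \eqref{crude} shows that $|R_{G_0}(x)|\le C\Lambda$ on $[1,2]$. So \eqref{up} and \eqref{down} also give $|R_\Omega(\lambda)|\le C\lambda^{d/2}$ for large $\lambda$. For bounded $\lambda$ this follows from \eqref{crude}, since $d<n$.
\end{proof}

To finish the proof of Theorem \ref{T:taub}, write
\[
R_\lambda(x)=\lambda^{-d/2}R_\Omega(\lambda x),\qquad A'=A/\Gamma(1+d/2).
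\]
We have
\[
\frac{|\Omega|}{(4\pi t)^{n/2}}-Z_\Omega(t)=t\int_0^\infty e^{-ty}R_\Omega(y)\,dy .
\]
Taking $t=v/\lambda$, the hypothesis says that for every $v>0$,
\[
\int_0^\infty e^{-vx}R_\lambda(x)\,dx\longrightarrow Av^{-1-d/2}=\int_0^\infty e^{-vx}A'x^{d/2}\,dx .
\]
The functions $x^{-d/2}R_\lambda(x)$ are uniformly bounded. By uniqueness of the Laplace transform, they converge weak-$*$ in $L^\infty(0,\infty)$ to the constant $A'$. Hence the average of $R_\lambda$ over any compact interval in $(0,\infty)$ converges to the average of $A'x^{d/2}$.

By \eqref{slow},
\[
R_\lambda(1)\ge R_\lambda(x)-C\omega(L)\quad\text{if }x\in[1+1/L,1+2/L].
\]
By \eqref{slow} with $\lambda x$ in place of $\lambda$,
\[
R_\lambda(1)\le R_\lambda(x)+C\omega(L)\quad\text{if }1/x\in[1+1/L,1+2/L].
\]
Average each inequality over its range of $x$, let $\lambda\to\infty$, and then let $L\to\infty$. This gives $R_\lambda(1)\to A'$. \qed

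\subsection{Proof of Theorem \ref{T:disk}}

Let $\Omega$ be $\D\setminus\gamma$ or, for $\kappa\le4$, one of its two components. Let $\chi$ be $1$ or the indicator of the corresponding side. By Lemma \ref{L:cont}, $m_r^\gamma$ converges weakly on $\C$ to a finite nonzero measure $\mu$ with $\mu(\partial\D)=0$. In particular $|\gamma|=0$. Since $\partial\Omega\subset\gamma\cup\partial\D$ and $d>1$, we also have $|(\partial\Omega)^r|=O(r^\eta)$. For $\kappa\le4$, $\partial\Omega$ is the union of $\gamma$ and a circular arc, so $\Cont(\partial\Omega)=\Cont(\gamma)$.

Put $\eps=\sqrt t$. The Dirichlet heat kernel of $\Omega$ at $(z,z)$ equals $(4\pi t)^{-1}\Prob[z+\eps b\subset\Omega]$. For $z\in\Omega$, the loop $z+\eps b$ leaves $\Omega$ exactly when it hits $\gamma\cup\partial\D$. The probability of hitting $\partial\D$ integrates to $O(\eps)$. Therefore
\begin{equation}\label{heat}
\frac{|\Omega|}{4\pi t}-Z_\Omega(t)=\frac1{4\pi t}\left(\int_\D\chi(z)f_1^\eps(z)\,dz+O(\eps)\right).
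\end{equation}

Let $0\le\varphi\le1$ be continuous, compactly supported in $\D$, and equal to $1$ on $B(0,1-v)$. By \eqref{tail},
\[
\eps^{-\eta}\int_\D(1-\varphi)f_1^\eps\,dz\le C\sum_{j\ge0}e^{-j}(j+1)^\eta\,m^\gamma_{(j+1)\eps}\big(\overline\D\setminus B(0,1-v)\big).
\]
Since $\sup_r m_r^\gamma(\overline\D)<\infty$, the upper limit of the right side as $\eps\downarrow0$ is at most $C\mu(\overline\D\setminus B(0,1-v))$. This tends to $0$ with $v$.

Theorem \ref{T:local} now shows that the integral in \eqref{heat} is $(A_\kappa\Cont(\gamma)+o(1))\eps^\eta$ when $\chi=1$, and half of this for one side. We have $\eps=o(\eps^\eta)$ and $\eps^\eta/t=t^{-d/2}$. So the hypothesis of Theorem \ref{T:taub} holds with $A=A_\kappa\Cont(\gamma)/(4\pi)$, or with half of this value, respectively. That theorem gives the result. \qed

\subsection{Loops and the Brownian frontier}

We now prove Theorem \ref{T:loop}. Let $\kappa\le4$. Zhan \cite[Section 4]{Zhan21} constructed $\sigma$-finite measures $\mathsf m_z$ on simple loops rooted at $z\in\C$, and the $\SLE_\kappa$ loop measure $\mathsf m$ on unrooted simple loops. They have the following properties.
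\begin{itemize}
\item Let $\tau$ be the exit time from a disk centered at $z$. Under $\mathsf m_z$, given $\tau<\infty$ and $\gamma[0,\tau]$, the rest of the loop is a chordal $\SLE_\kappa$ from $\gamma(\tau)$ to $z$ in the complement of $\gamma[0,\tau]$ in the sphere.
\item Almost every loop has a finite Minkowski content measure $\mu_\gamma$, which charges every arc. Forgetting the root,
\[
\mathsf m(d\gamma)\,\mu_\gamma(dz)=\mathsf m_z(d\gamma)\,dz .
\]
\end{itemize}
Let $\Omega$ be the inside of the loop, and define $f_1^\eps$ using the whole loop. Say that $\gamma$ is good in an open set $O$ if, vaguely in $O$,
\[
m^\gamma_\eps\to\mu_\gamma\qquad\text{and}\qquad\eps^{-\eta}1_\Omega(w)f_1^\eps(w)\,dw\to\tfrac12A_\kappa\,\mu_\gamma(dw).
\]

Apply Theorem \ref{T:local} and Lemma \ref{L:cont} to the part of the loop after $\tau$. The set $\Omega$ is one of the two sides of this part, and the theorem holds for both. On compact subsets of $\C\setminus\gamma[0,\tau]$, adding the initial arc changes $f_1^\eps$ by an amount exponentially small in $1/\eps$. So $\mathsf m_z$-almost every loop with $\tau<\infty$ is good in $\C\setminus\gamma[0,\tau]$. Shrinking the disk along a sequence shows that $\mathsf m_z$-almost every loop is good in $\C\setminus\{z\}$.

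By the second property, $\mathsf m$-almost every loop is good in $\C\setminus\{z\}$ for $\mu_\gamma$-almost every $z$. This holds in particular for two distinct points $z$, so the loop is good in $\C$. Thus $\Cont(\gamma)=\mu_\gamma(\C)\in(0,\infty)$, and
\[
\frac{|\Omega|}{4\pi t}-Z_\Omega(t)=\frac1{4\pi t}\int_\Omega f_1^{\sqrt t}(w)\,dw\sim\frac{A_\kappa}{8\pi}\Cont(\gamma)\,t^{-d/2}.
\]
Theorem \ref{T:taub} gives \eqref{WB}.

For $\kappa=8/3$, the measure $\mathsf m$ is a constant multiple of the image of the Brownian loop measure under taking the outer boundary \cite{Wer,Zhan21}. The Brownian loop measure is a mixture of translated and rescaled copies of the law of $b$. The validity of \eqref{WB} is invariant under translation and scaling. Hence it holds almost surely for the domain enclosed by the outer boundary of $b$. \qed

\appendix

\section{The Minkowski content measure}\label{A:cont}

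Lawler and Rezaei \cite[Theorem 1.1]{LR} proved the following for $\SLE_\kappa$ in $\Half$. Almost surely $\Theta_t=\Cont(\gamma[0,t])$ exists for all $t$, is continuous and strictly increasing, and satisfies $\Cont(\gamma[s,t])=\Theta_t-\Theta_s$ for $s<t$. We record the consequences used above.

\begin{lemma}\label{L:cont}
For $\SLE_\kappa$ in a domain $D$, almost surely $m_r^\gamma$ converges vaguely in $D\cap\C$ to a locally finite measure $\mu$. If $D=\D$, then $m_r^\gamma$ converges weakly on $\C$ to a finite nonzero measure $\mu$ with $\mu(\partial\D)=0$.
\end{lemma}

\begin{proof}
In $\Half$, divide $\gamma[0,t]$ into finitely many arcs $A_i$ of small diameter. Then $m_r^{\gamma[0,t]}\le\sum_im_r^{A_i}$, and the total masses of the two sides have the same limit. Their difference therefore tends to $0$ in total variation. Refining the division shows that $m_r^{\gamma[0,t]}$ converges weakly to the image of $d\Theta$ on $[0,t]$ under $\gamma$.

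Near any point, a conformal map $\psi$ multiplies distances by $|\psi'|(1+o(1))$ and areas by $|\psi'|^2(1+o(1))$. So the convergence passes to conformal images, with the limit weighted by $|\psi'|^d$. Transience now gives the first assertion.

For $D=\D$ the map $\Phi^{-1}$ is a M\"obius transformation. The same argument gives weak convergence on $\C$ for each initial arc $\gamma[0,t]$. The time reversal of $\gamma$ is again an $\SLE_\kappa$ \cite{Zhan08,MS}. Hence the upper Minkowski content of $\gamma[t,\infty]$ is finite for large $t$ and tends to $0$ as $t\to\infty$. This proves weak convergence for the whole curve.

Finally, let $O_v=\{z:\big||z|-1\big|<v\}$. Lemma \ref{L:upper} gives
\[
\E[m_r^\gamma(O_v)]\le Cr^{1-\eta}+C\int_{1-v<|z|<1}(1-|z|)^{-\eta}\,dz\le C(r^{1-\eta}+v^{1-\eta}).
\]
Since $O_v$ is open, Fatou's lemma gives $\E[\mu(O_v)]\le Cv^{1-\eta}$. So $\mu(\partial\D)=0$ almost surely.
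\end{proof}

\section{A Brownian bridge estimate}\label{A:bridge}

We verify \eqref{reg} for $f_1$. Let $K,K'$ be $(M,v)$-close, where we may assume $M\ge2$ and $v\le1/16$. The probability that $b$ leaves $B(0,M-1)$ is at most $Ce^{-M}$. Suppose that $b$ stays in this ball and hits $K$ but not $K'$. Then $b$ comes within $v$ of a connected subset of $K'$ of diameter at least $1$, and it avoids $K'$.

By time reversal, at the cost of a factor $2$, we may assume that the approach occurs by time $1/2$. The law of $b[0,3/4]$ has density at most $4$ with respect to that of Brownian motion. Apply the strong Markov property at the first such approach. The probability that the Brownian motion then moves a distance $\sqrt v$ without hitting $K'$ is at most $Cv^{1/4}$, by the Beurling estimate. The probability that it fails to move this distance within time $1/4$ is at most $Cv$. Hence
\[
f_1(K)-f_1(K')\le C(v^{1/4}+e^{-M}),
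\]
and the same bound holds with $K$ and $K'$ exchanged.

\end{document}
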